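\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\dist}{\operatorname{dist}}
\begin{document}

\title{\textbf{A continuum of pure states in the Potts model on the cubic lattice}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the homogeneous nearest-neighbor $q$-state Potts ferromagnet on
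$\Z^3$, $q\geq3$, has a continuum of pure (extremal) Gibbs states at every
sufficiently low temperature. The states are built from three phases meeting
along a line. Two of the three interfaces are rigid coordinate halfplanes, and
they pin the line. The third leaves it at an angle $\theta$, which can be read
off from almost every configuration and takes a continuum of values. No wall or
other inhomogeneity is present in the infinite system.
\end{abstract}

\section{Introduction}

How many pure states does a lattice ferromagnet have? On $\Z^2$ the answer is
known. Below the critical temperature the Ising model has two \cite{A,Hi} and
the $q$-state Potts model has $q$ \cite{CDIV}. On $\Z^3$ an interface parallel
to a coordinate plane is rigid at low temperature. This was shown by Dobrushin
\cite{D} for the Ising model and by Gielis and Grimmett \cite{GG} for the Potts
model, and it gives countably many further states. For the Ising model no others
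are expected; see \cite{MM} and the review in \cite{Co}. The only continuous
parameter in sight is the direction of an interface, and a tilted interface
should fluctuate too much to define a state. Laslier and Lubetzky \cite{LL}
recently established such fluctuations on tilted tori.

Uncountable families of pure states are known on hyperbolic lattices
\cite{DCL,V}, for height functions that model interfaces in four or more
dimensions \cite{AGP}, and on trees and for some special interactions (see the
references in \cite{ANS}). To our knowledge none was known for an Ising or Potts
ferromagnet on $\Z^3$.

Abraham, Newman and Shlosman \cite{ANS} showed that the direction of a rough
interface does label a pure state if one end of the interface is held fixed.
They obtained a continuum of pure states for the Ising model on a halfplane,
where a boundary condition does the holding, and they suggested that halfspaces
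of higher dimension behave similarly.

We show here that in three dimensions, with three or more colors, the boundary
can be dispensed with. Let a third phase fill a quadrant times a line. Its two
faces are rigid, so their common edge cannot move. An interface between the other
two phases can hang from this edge like a door from a hinge. The result is a
continuum of pure states for the standard translation-invariant model on all of
$\Z^3$.

It is classical in continuum thermodynamics that force balance need not
determine the angles at a junction of faceted interfaces \cite{HC}. The
macroscopic theory of phase coexistence in the Potts model is due to Cerf and
Pisztora \cite{CP}. To obtain Gibbs states we need two further facts. First, the
hinge must be pinned on the scale of the lattice, uniformly in the volume,
although no convergent expansion is available for the interface attached to it.
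For this we combine Dobrushin's method of walls with a symmetrization
inequality. Second, uncountably many directions must really occur, which would
fail if the equilibrium crystal were a polyhedron. We exclude this by uncrossing
interfaces of different slopes. That idea comes from the proofs of strict
convexity for height functions by Sheffield \cite{Sh} and by Lammers and Tassy
\cite{LT}, though we implement it differently.

Section~\ref{def} fixes the notation and Section~\ref{main} states the results.
Section~\ref{zero} treats ground states. Sections~\ref{tools}--\ref{single}
contain the low temperature estimates for the rigid interfaces and for the tilted
one. The hinge is pinned in Section~\ref{hinge}, the slope is controlled in
Section~\ref{slope}, and the possible slopes are counted in Section~\ref{many}.
The theorems are proved in Section~\ref{end}.

\section{Definition of the model}\label{def}

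The spins take values in $\{1,\dots,q\}$, called colors, and the Hamiltonian is
\[
H(\sigma)=-\sum_{u,v\text{ n.n.}}\mathbf 1\{\sigma_u=\sigma_v\}.
\]
The inverse temperature is $\beta$. Sites are written $(x,y,z)$, and we put
$t=x+z$.

Our states are limits of states on the cylinder
$\LL=\Z\times(\Z/L\Z)\times\Z$, with $L$ even. A \emph{slice} is a plane of
constant $y$. \emph{Rows} and \emph{columns} are lines in the $x$ and $z$
directions, and the \emph{hinge} is the line $x=z=0$. The \emph{layer}
$\Lambda_t$ is the set of sites with a given $t$; on it we use the coordinates
$(y,z)$. In any layer put $A_m=\{z\leq m\}$. A \emph{profile} is a subset $A$ of
a layer for which $A\triangle A_0$ is finite, and we set
\[
h(A)=|A\setminus A_0|-|A_0\setminus A|.
\]
The boundary condition $A$ gives color 1 to $A$ and color 2 to the rest of the
layer.

The \emph{strip} $[t_1,t_2]$ has free spins in the layers $t_1<t<t_2$ and fixed
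spins on its \emph{walls} $\Lambda_{t_1},\Lambda_{t_2}$. Its \emph{inner edges}
join two free sites. Its \emph{wall edges} join a wall to the next layer of the
strip. Strips are unbounded in $z$. All quantities are defined by truncating at
large $|z|$, with color 1 below and color 2 above, and then removing the
truncation. The limits exist because the cross-section is bounded, and
correlation inequalities pass to them.

On $\{t\leq0\}$ define the \emph{corner configuration}
\[
\chi^0(x,y,z)=\begin{cases}1&\text{if }x\geq0,\\ 2&\text{if }z\geq1,\\
3&\text{if }x\leq-1\text{ and }z\leq0.\end{cases}
\]
On $\Lambda_0$ it is the boundary condition $A_0$. For $0\leq m\leq n$ we
consider two systems:
\begin{itemize}
\item the \emph{three-color strip} $[-n,n]$, with $\chi^0$ on $\Lambda_{-n}$ and
$A_m$ on $\Lambda_n$;
\item the \emph{two-color strip} $[0,n]$, with $A_0$ on $\Lambda_0$ and $A_m$ on
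$\Lambda_n$.
\end{itemize}
The reflection $(x,z)\mapsto(z-1,x+1)$, combined with the exchange of colors 1
and 2, preserves $\chi^0$ and replaces $m$ by $n-m$. We call it \emph{the
symmetry}.

\section{Main theorems for low temperature}\label{main}

Let $\theta\in(0,\pi/2)$. The ray in the direction $(\cos\theta,\sin\theta)$
divides the halfplane $\{x+z>0\}$ into a lower and an upper open sector. We say
that a configuration on $\Z^3$ \emph{has angle $\theta$} if the following holds
in every slice. For every closed disc $O$ with rational center and radius in the
lower (resp., upper) sector, and all large integers $N$, at least nine tenths of
the sites in $NO$ have color 1 (resp., 2). These are tail events, and they are
disjoint for different $\theta$.

\begin{theorem}\label{t1}
Let $q\geq3$ and let $\beta\geq\beta_0(q)$ be large enough. There is a set
$\Theta\subset(0,\pi/2)$ with the cardinality of the continuum such that, for
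every $\theta\in\Theta$, the $q$-state Potts model on $\Z^3$ has a pure Gibbs
state in which almost every configuration has angle $\theta$.
\end{theorem}

The symmetry group of the model is countable, so a continuum of pure states
remains after identifying symmetric ones. The proof also gives a
three-dimensional counterpart of the existence result of \cite{ANS}, which
includes the Ising case.

\begin{theorem}\label{t2}
For $q\geq2$ and $\beta$ large enough, the same conclusion holds for the model
on the halfspace $\{x+z>0\}$ with the boundary condition $A_0$.
\end{theorem}

We expect that one can take $\Theta=(0,\pi/2)$, but we do not prove this. Nor do
we classify all pure states.

\section{Zero temperature case}\label{zero}

Throughout, $c\geq1$ denotes constants that depend only on $q$, and $C$ denotes
constants that may also depend on $\beta$. Their values change from line to line.
They never depend on $n$ or $L$.

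We work in the layers $-n\leq t\leq0$, in one of two cases. In the \emph{corner
case}, $\chi^0$ is as above. It changes across a set $F$ of $2nL$ edges, made of
a horizontal \emph{facet} $F_H$ and a vertical facet $F_V$. In the \emph{flat
case}, $\chi^0$ stands instead for the coloring by 1 on $\{z\leq0\}$ and by 2 on
$\{z\geq1\}$, and $F=F_H$.

Let $\chi$ be a coloring by $\{0,1,\dots,q\}$ that equals $\chi^0$ on
$\Lambda_{-n}$ and outside a finite set. In the flat case assume that on
$\Lambda_0$ it is $A_m$, with $m\leq0$. Let $\Gamma$ be a finite set of edges
containing every edge across which $\chi$ changes. Put
\[
X=|\Gamma|-|F|,\quad w=|\{v\in\Lambda_0:\chi_v\neq\chi^0_v\}|,\quad
w_3=|\{v\in\Lambda_0:\chi_v=3\}|.
\]
Call a row or column \emph{good} if $\chi=\chi^0$ at both of its ends and it
contains as many edges of $\Gamma$ as of $F$. Otherwise call it \emph{bad}.

\begin{lemma}\label{lines}
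(i) $X\geq w-w_3\geq0$.

(ii) The bad lines, the edges of $\Gamma$ on them, and the edges of $\Gamma$ in
the $y$ direction number at most $c(X+w)$.

(iii) The distance between an edge of $\Gamma$ on a good line and the edge of $F$
on that line is at most the number of bad lines in its slice.
\end{lemma}

\begin{proof}
A row and a column lead from each $v\in\Lambda_0$ to $\Lambda_{-n}$. Together
they contain one edge of $F$ if their far ends have different colors, and none
otherwise. They contain at least as many edges of $\Gamma$. If
$\chi_v\notin\{\chi^0_v,3\}$, then $\chi_v$ differs from both far ends, and they
contain at least two. This gives (i).

A line with correct ends contains at least as many edges of $\Gamma$ as of $F$.
At most $2w$ lines have a wrong end, and each of them lacks at most one edge.
This gives (ii).

If the edge on a good column is displaced by $j$, then $j$ rows meet that column
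in a color which $\chi^0$ does not take on them. These rows are bad. The same
holds with rows and columns exchanged, which gives (iii).
\end{proof}

In each slice, the edges between two consecutive layers form an infinite
\emph{zigzag} path, which leads from color 1 to color 2. So every configuration
of the three-color strip has at least $nL$ broken edges between $\Lambda_0$ and
$\Lambda_n$, and more if $w_3>0$. By Lemma~\ref{lines} the ground states
equal $\chi^0$ on $\{t\leq0\}$. On $\{t\geq0\}$ they have a monotone staircase
starting from the hinge, the same in all slices. These are the staircases of
\cite{ANS}, with the third phase in place of the wall.

\section{Low temperature case: preliminaries}\label{tools}

\subsection{The random-cluster representation}

See \cite{Gr} for the standard facts used here. Let $\varphi$ be the
random-cluster measure of a strip, with $p=1-e^{-\beta}$ and all wall sites
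wired. Given a boundary condition, let $D$ be the event that no open path joins
wall sites of different colors. Then $\varphi(D)$ is the Potts partition function
divided by the one with a constant boundary condition. The Potts state is
obtained from $\varphi(\,\cdot\mid D)$ by coloring the clusters. Put
\[
\varepsilon=(1-p)/p,\qquad \delta=\varepsilon^{1/5},\qquad a=4\delta .
\]
We take $\beta$ so large that these numbers are small in terms of all the
constants $c$. We have
\begin{equation}\label{fe}
\varepsilon/2\leq\varphi(e\text{ is closed}\mid\text{the other edges})\leq q\varepsilon .
\end{equation}
We also use the \emph{soft} measure $\psi$. It differs from $\varphi$ only in
that the wall edges have the smaller parameter $1-a$.

Two edges are \emph{adjacent} if they lie on a common unit square, and
connectedness of sets of edges refers to this relation. There are at most
$c^{i+j}$ sets of $j$ edges all of whose components touch a given set of $i$
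edges.

Let $W$ be $\LL$ or a halfspace $W_R=\{t\leq R\}$. Its cycles are generated by
its unit squares and one cycle around the cylinder. This has two standard
consequences (see \cite{Ti}, or use the Mayer--Vietoris sequence).
\begin{itemize}
\item[(G1)] If a set of sites and its complement in $W$ are connected, and one of
them contains a cycle around the cylinder, then its edge boundary is connected.
\item[(G2)] Let $M$ be a set of edges. Let $\cN$ be a connected subgraph that
contains a cycle around the cylinder and every square of $W$ with an edge in $M$.
Then each component of the graph $W\setminus M$ meets $\cN\setminus M$ in a
connected graph, which we call its \emph{rim}.
\end{itemize}
We also need the usual low temperature locality.
\begin{itemize}
\item[(Loc)] Take two random-cluster measures, each conditioned on some edges
being open. Suppose that within distance $r$ of $e$ both have parameter $p$ and
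the same conditioning. Then their probabilities that $e$ is open differ by at
most $c2^{-r}$.
\end{itemize}
To see this, couple the free and wired measures of the ball monotonically while
exploring the closed components of the free configuration that touch the
boundary. They come near $e$ with probability at most $c2^{-r}$. Otherwise $e$ is
enclosed by an open rim, inside which the two laws agree.

We extend edge configurations to the \emph{exterior}, that is, to the walls and
the halfspaces behind them. The colors there are given by $\chi^0$, or by
extending $A_m$ along rows. An exterior edge is closed exactly when its ends have
different colors. Exterior edges are not counted in $|\cdot|$.

In the two- or three-color strip, and for $0\leq R<n$, let $M_R$ be the union of
those components of closed edges in $W_R$ that contain an exterior edge. Here
adjacency uses only squares of $W_R$. Let $\cN(M)$ consist of the exterior part
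of $W_R$ and all squares of $W_R$ with an edge in $M$. The event $\{M_R=M\}$ says
that $M$ is closed and $\cN(M)\setminus M$ is open. So all rims are open. On $D$
it follows that $M_R$ separates the exterior colors within $W_R$. We call such
values of $M_R$ \emph{admissible}.

Let $\per(M)$ be the number of edges of $M$, exterior or not, with an endpoint in
$\Lambda_R$. At most $2\per(M)+1$ components of $W_R\setminus M$ meet
$\Lambda_R$. A site of $\Lambda_R$ is \emph{capped} if no open path in $W_R$
joins it to $\cN(M_R)$. An uncapped site has the color of the rim of its
component.

\subsection{Sorting}

Given elements $\xi^1,\dots,\xi^J$ of a finite product of finite chains, let
$\xi^{(1)}\leq\dots\leq\xi^{(J)}$ be obtained by sorting each coordinate. We use
the following extension of the Ahlswede--Daykin inequality, due to Rinott and
Saks \cite{RS} and to Aharoni and Keich \cite{AK}. For nonnegative functions,
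\begin{equation}\label{rs}
\prod_jg_j(\xi^j)\leq\prod_jg'_j(\xi^{(j)})\ \text{ for all }(\xi^j)
\quad\Longrightarrow\quad\prod_j\sum_\xi g_j(\xi)\leq\prod_j\sum_\xi g'_j(\xi).
\end{equation}
A positive function $g$ is \emph{log-supermodular} if
$g(\xi)g(\xi')\leq g(\xi\vee\xi')g(\xi\wedge\xi')$. It suffices to check this
for changes of two coordinates. The property survives summation over some of the
coordinates. It implies that sorting does not decrease $\prod_jg(\xi^j)$, and
that conditional laws increase stochastically with the conditioning.

The next lemma is the lattice condition for the fuzzy Potts model \cite{Ha}, with
a two-color boundary.

\begin{lemma}\label{fuzzy}
Consider a Potts model on a finite graph with couplings $J_e\geq0$ and a set of
boundary sites. For a $\{0,1\}$-valued $\xi$, let $g(\xi)$ be the total weight of
the configurations with $\{\sigma=1\}=\{\xi=1\}$ in which the remaining boundary
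sites have color 2. Then $g(\xi)\exp(-\sum_{uv}J_{uv}\xi_u\xi_v)$ is
log-supermodular, and hence so is $g$.
\end{lemma}

\begin{proof}
For a set $E$ of edges, let $\mathcal Z(E)$ be the partition function of the
model with colors $2,\dots,q$, boundary color 2, and couplings only on $E$. Up to
a product of one-site factors, the function in question is $\mathcal Z(E_\xi)$,
where $E_\xi$ is the set of edges inside $\{\xi=0\}$. Now $\mathcal Z$ is
increasing. It is log-supermodular, because with a constant boundary color the
events $\{\sigma_u=\sigma_v\}$ are positively correlated, by the FKG inequality
for the random-cluster measure. Finally,
$E_{\xi\vee\xi'}=E_\xi\cap E_{\xi'}$ and
$E_{\xi\wedge\xi'}\supset E_\xi\cup E_{\xi'}$.
\end{proof}

For a strip of width $n$ with profiles $A,B$ on its walls, put
\[
Z_n(A,B)=\varphi(D),\qquad Y_n(A,B)=\psi(D).
\]
Write $Z_n(m)$ and $Y_n(m)$ when $(A,B)=(A_0,A_m)$. We have $Z_n\leq Y_n\leq1$.
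Both functions are invariant under simultaneous translations of $A$ and $B$. By
Lemma~\ref{fuzzy} both are log-supermodular in $(A,B)$.

\begin{lemma}\label{steiner}
For all profiles $A,B$ and all real $\lambda$,
\[
Y_n(A,B)\,e^{\lambda(h(B)-h(A))}\leq\sup_{m\in\Z}Y_n(m)\,e^{\lambda mL}.
\]
\end{lemma}

\begin{proof}
Sort the $L$ translates of $(A,B)$ in the $y$ direction. The sorted pairs do not
depend on $y$, and the sums of the values of $h$ are unchanged. So we may assume
that $A$ and $B$ do not depend on $y$. Write $h(A)=iL$ and $h(B)=jL$. Now sort the
translates of $(A,B)$ by $1,\dots,J$ in the coordinate $z$. Apart from a number
of exceptions that is bounded as $J\to\infty$, the sorted pairs have the form
$(A_{i+l},A_{j+l})$. Hence $Y_n(A,B)^J\leq Y_n(j-i)^{J-O(1)}$. Let $J\to\infty$.
\end{proof}

\section{The rigid interfaces}\label{facets}

We treat the two cases of Section~\ref{zero} together. In the corner case the
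measure is $\varphi$ for the three-color strip, and $\Gamma=M_0$. In the flat
case the measure is $\psi$ for the strip $[-n,0]$, with boundary conditions $A_0$
and $A_m$, where $m\leq0$. There $\Gamma$ is the union of the closed components
in $\LL$ that contain an exterior edge, and $\cN(\Gamma)$ is defined in $\LL$. We
call this $\Gamma$ admissible if it is connected and separates the two colors.
By (G1) that is so on $D$.

In both cases we consider only admissible $\Gamma$, and $\Pr(\Gamma)$ denotes its
probability without conditioning on $D$. Let $\chi$ give each infinite component
of the complement of $\Gamma$ its exterior color, and each finite component the
color 0. This defines $w$ and $w_3$. Let $Z_F$ be the value of $\varphi(D)$ for
the strip $[-n,0]$ with $\chi^0$ on both walls. Put $\varepsilon_e=a/(1-a)$ for
soft edges and $\varepsilon_e=\varepsilon$ for the others.

\begin{lemma}\label{dob}
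Let $L\geq n$. To each $\Gamma$ one can associate an integer $k\geq L$ and a pair
$(\chi^\circ,\Gamma^\circ)$ as in Section~\ref{zero}, with $\chi^\circ=\chi$ on
$\Lambda_0$, such that the following hold with $X=|\Gamma^\circ|-|F|$.

(a) $k\leq c(X+w+L)$.

(b) In the corner case, some connected set of at most $ck$ edges contains the
hinge and all edges of $\Gamma$ within distance 3 of $\Lambda_0$.

(c) With $\operatorname{wt}(\Gamma)=\varepsilon^{-|F|}\prod_{e\in\Gamma^\circ}\varepsilon_e$,
we have for every $j$
\[
\sum_{\Gamma:\,k=j}\frac{\Pr(\Gamma)}{\operatorname{wt}(\Gamma)}\leq c^jZ_F .
\]
\end{lemma}

\begin{proof}
We adapt Dobrushin's groups of walls \cite{D,GG}. The construction is described
for $F_H$. In the corner case it is also carried out for $F_V$, using the
symmetry.

\emph{Step 1: groups.} Let $\BB=\{-n,\dots,-1\}\times(\Z/L\Z)$, and for
$b=(x,y)\in\BB$ put $r(b)=\dist(x,\{-n,0\})/10$. The position of an edge is that
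of its initial endpoint. The \emph{zone} consists of the edges over sites
$b\in\BB$ with $|z|\leq r(b)$. Let $\nu(b)$ be the number of zone edges of
$\Gamma$ over $b$.

Call $b$ \emph{flat} if $r(b)\geq100$, $\nu(b)=1$, and this one edge is vertical,
has $|z|\leq r(b)/4$, and has at its lower and upper ends the colors that
$\chi^0$ has below and above $F_H$. Neighboring flat sites carry their edges at
the same height. Around each non-flat $b$ draw the square of radius
$3+\sqrt{\nu(b)}$ in $\BB$. A \emph{group} is a component of the union of these
squares, with diagonal neighbors allowed. Every site within distance 3 of the
complement of the groups is flat.

A group is \emph{large} if its cardinality is at least the minimum of $r$ on it,
or if it carries a zone edge of $\Gamma$ with $|z|>r/2$. Groups that wind around
the cylinder are large, including those at the two ends of $\BB$. A group that is
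not large is a planar set, and $r$ varies by at most a tenth on it and its holes.

Let $\cG$ be the union of the large groups and of the groups that surround a
large one. The components of $\BB\setminus\cG$ are the \emph{terraces}. The
\emph{core} consists of all non-exterior edges of $\Gamma$ except the zone edges
over terraces (of either facet). Let $k$ be the size of the core plus the total
size of $\cG$.

\emph{Step 2: two modifications.} A terrace $T$ contains each of its groups
together with the holes of that group. The outer boundary of such a group is a
connected set of flat sites. So outside the filled groups, all zone edges of
$\Gamma$ over $T$ have one height $h_T$, and $|h_T|\leq0.3\,r$ throughout $T$.
Over $T$, the coloring $\chi$ has the upper color near the top of the zone and
the lower color near the bottom.

Define $\Gamma^\circ$ by replacing the zone edges of $\Gamma$ over each $T$ by the
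flat sheet at height $h_T$. Define $\Gamma^*$ by taking only these zone edges,
translated vertically by $-h_T$, and adding the edges of $F$ over $\cG$. Changing
$\chi$ in the same two ways gives colorings $\chi^\circ$ and $\chi^*$, which
change only across $\Gamma^\circ$ and $\Gamma^*$ respectively. The set $\Gamma^*$
stays inside the zones, and $\chi^*=\chi^0$ on both walls. Every component of
$\Gamma^\circ$ or $\Gamma^*$ is still attached to the exterior. The triple
$(\cG,\Gamma^\circ,\Gamma^*)$ determines $\Gamma$, and
\begin{equation}\label{sizes}
|\Gamma|-|\Gamma^\circ|=|\Gamma^*|-|F| .
\end{equation}

\emph{Step 3: proof of (a).} Apply Lemma~\ref{lines} to $\Gamma^\circ$. In a slice
with $j$ bad lines, the edge on a good column has $|z|\leq j$. All but $c(j+1)$
columns of that slice have $r\geq4j+100$. Call the edges on good columns with this
property \emph{proper}, and likewise for $F_V$. All but $c(X+w+L)$ edges of
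$\Gamma^\circ$ are proper, and all but $c(X+w+L)$ sites of $\BB$ carry a proper
edge. A site of $\cG$ whose only zone edge is proper is flat. So the sum of
$1+\nu(b)$ over the non-flat $b\in\cG$ is at most $c(X+w+L)$. This bounds
$|\cG|$, and then the size of the core.

\emph{Step 4: counting, and proof of (b).} Every component of the core reaches the
edge over a flat site, or reaches the exterior part of $\Gamma$. So a component
containing a zone edge over $b$ with $|z|>r(b)/2$ has at least $r(b)/c$ edges.

Project the core vertically, moving points that fall outside $\BB$ to the nearer
end, and take the union with $\cG$. Give each component of this union a mass: the
number of its sites in $\cG$ plus the number of core edges projected to it. A
component that contains a large group is within $c$ times its mass of an end of
$\BB$. A group that surrounds a large one is within its own diameter of it. Adding
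straight segments, we find that $\cG$ lies in a connected set of at most $ck$
sites containing the ends of $\BB$. So there are at most $c^k$ choices for $\cG$.

Given $\cG$, explore $\Gamma^\circ$ from the exterior. On reaching a zone edge over
a terrace we know the whole sheet over that terrace. Hence at most $ck$ edges have
to be queried, and there are at most $c^k$ choices for $(\cG,\Gamma^\circ)$.

In the corner case, an edge of $\Gamma$ near $\Lambda_0$ at distance $j$ from the
hinge is at distance at least $j/c-c$ from the zones. It belongs to a component of
the core of at least that size. Joining each such component to the hinge by a
shortest path proves (b).

\emph{Step 5: weights.} Let $\varphi^*$ be the ordinary measure of the strip
$[-n,0]$. Let $E^*$ be the event that $\Gamma^*$ is closed and all other edges of
that strip adjacent to it are open. These events are disjoint for different
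$\Gamma^*$, and each implies $D$. So their $\varphi^*$-probabilities sum to at most
$Z_F$. It remains to show that
\begin{equation}\label{cmp}
\Pr(\Gamma)\leq c^k\operatorname{wt}(\Gamma)\,\varphi^*(E^*).
\end{equation}
Let $\kappa$ and $\kappa^*$ be the numbers of finite components cut off by $\Gamma$
and $\Gamma^*$. Opening these sets and using (G2) gives
\begin{gather*}
\Pr(\Gamma)\leq q^{\kappa}\Pr(\cN(\Gamma)\text{ open})\prod_{e\in\Gamma}\varepsilon_e,\\
\varphi^*(E^*)\geq q^{\kappa^*}\varphi^*(\cN(\Gamma^*)\text{ open})\,\varepsilon^{|\Gamma^*|},
\end{gather*}
where only non-exterior edges are involved. A finite component either is enclosed
in the zone over a terrace, and is then preserved, or touches the core. So
$\kappa\leq\kappa^*+2k$.

Write the two probabilities on the right as products of one-edge conditional
probabilities, in a lexicographic order invariant under translations in $x$ and
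$z$. All factors lie in $[1/2,1]$. Let $b$ be a terrace site at distance $j$ from
$\cG$. The squares of Step 1 drawn around terrace sites do not meet $\cG$, so
$\nu(b)\leq j^2$. Also $j\leq10r(b)$. Hence, within distance $j/100-3$ of a zone
edge of $\Gamma$ over $b$, the set $\cN(\Gamma)$ is a translate of
$\cN(\Gamma^*)$, and there is no wall. By (Loc), the logarithms of the
corresponding factors differ in total by at most
\[
c\sum_{b}\dist(b,\cG)^2\,2^{-\dist(b,\cG)/100}\leq c|\cG| .
\]
At most $ck$ factors are left unmatched. With (\ref{sizes}) this proves
(\ref{cmp}).
\end{proof}

\section{The tilted interface}\label{single}

Let $0\leq m\leq n$. Closing a staircase shows that
$Z_n(m)\geq(\varepsilon/2)^{nL}$. On the other hand, $D$ requires a connected closed
set that is attached to the exterior and meets every zigzag, so
$Z_n(m)\leq(c\varepsilon)^{nL}$. Fix a sequence of even $L\to\infty$ along which
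all the limits
\[
d(n,m)=-\lim L^{-1}\log Z_n(m)
\]
exist. \emph{From now on $L$ belongs to this sequence and is large, depending on
$n$.} Put
\[
f_n(\lambda)=\max_{0\leq m\leq n}\{\lambda m-d(n,m)\},
\]
and let $m_n=m_n(\lambda)$ be a maximizer. The FKG inequality and the comparison of
boundary conditions give $Z_{n+n'}(m+m')\geq Z_n(m)Z_{n'}(m')$. Hence
$f_{n+n'}\geq f_n+f_{n'}$, and
\[
f(\lambda)=\lim_n f_n(\lambda)/n=\sup_nf_n(\lambda)/n
\]
is a convex function with slopes in $[0,1]$. One should think of $\lambda$ as a
force pulling on the far end of the interface, and of $f'(\lambda)$ as the
resulting slope $z/t$.

The bounds on $Z_n(m)$ give
$|f(\lambda)-\log\varepsilon-\max(\lambda,0)|\leq c$. So we can fix $\lambda_0$,
\emph{depending only on $q$}, such that $f$ is not affine on
$(-\lambda_0,\lambda_0)$. From now on $|\lambda|\leq\lambda_0$.

\begin{proposition}\label{tilt}
For all profiles $A,B$,
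\[
Y_n(A,B)\leq\exp\{Lf_n(\lambda)-\lambda(h(B)-h(A))+CL\}.
\]
\end{proposition}

\begin{proof}
First let $m\leq0$ and use the flat case of Lemma~\ref{dob}. By Lemma~\ref{lines},
$X\geq w=|m|L$. The set $\Gamma^\circ$ meets every zigzag, so it has at least
$(n-2)L$ inner edges. Hence $\operatorname{wt}(\Gamma)\leq e^{CL}(2a)^X$, and
\begin{equation}\label{flat}
Y_n(m)\leq e^{CL}Z_n(0)\sum_{X\geq|m|L}(ca)^X\leq e^{CL-\lambda_0|m|L}Z_n(0).
\end{equation}
The symmetry gives the corresponding bound for $m\geq n$.

Now let $0<m<n$. We pass from $\psi$ to $\varphi$ in four stages, restoring the
full coupling on one monochromatic half of one wall at a time. Consider the half
$A_0$ of the first wall. That stage multiplies the partition function by the
expectation of an increasing function of $\mathbf 1\{\sigma=1\}$. By
Lemma~\ref{fuzzy}, this factor can only decrease if we lower the boundary
condition on the other wall from $A_m$ to $A_0$. The normalizing partition
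functions do not depend on the boundary condition. So the stage multiplies the
probability of $D$ by at least as much as it does for $(A_0,A_0)$. Since $D$ is
decreasing and all intermediate measures lie between $\psi$ and $\varphi$, the
latter factor is at least $Z_n(0)/Y_n(0)$. By (\ref{flat}) this is at least
$e^{-CL}$.

For the half $A_m$ of the second wall, compare in the same way with
$(A_{m-n},A_m)$. For the two halves of color 2, use $\mathbf 1\{\sigma=2\}$ and
compare with $(A_0,A_n)$ and $(A_m,A_m)$. Thus $Y_n(m)\leq e^{CL}Z_n(m)$. Together
with (\ref{flat}) and Lemma~\ref{steiner}, this proves the claim.
\end{proof}

The purpose of the soft walls is that they let us cut a strip along a layer. The
next lemma holds in both the two- and the three-color strip.

\begin{lemma}\label{cut}
Let $0\leq R<R'\leq n$, let $M$ be an admissible value of $M_R$, let $B,B'$ be
profiles, and let $\cK\subset\Lambda_R$ be finite. Let $\cE$ be the event that all
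sites of $\cK$ are capped and that there is a set $U$ of sites with the following
properties. Its edge boundary in the strip $[R,R']$ is closed; it agrees with $B$
at the uncapped sites of $\Lambda_R$; and it differs from $B'$ in at most $j$ sites
of $\Lambda_{R'}$. Then
\[
\varphi(\cE\mid M_R=M)\leq c^{\per(M)}\,\delta^{|\cK|-2j}\,Y_{R'-R}(B,B').
\]
\end{lemma}

\begin{proof}
Let $\varphi'=\varphi(\,\cdot\mid\cN(M)\text{ open})$. On the edges outside
$\cN(M)$, the density of $\varphi(\,\cdot\mid M_R=M)$ with respect to $\varphi'$ is
at most $q^{2\per(M)+1}$. So we may work with $\varphi'$, keeping $\cN(M)$ in the
definition of capped sites. Call a site of $\Lambda_{R'}$ capped if no open path in
$\{t\geq R'\}$ joins it to $\Lambda_n$. Under $\varphi'$ all uncapped sites are
connected to the wired boundary. Below, inner and wall edges are those of
$[R,R']$.

Suppose that $i$ given sites are capped. Fill the holes in the union of their
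clusters, taken in the respective halfspaces. By (G1), the boundaries of the
resulting components are disjoint connected sets of closed edges, each surrounding
one of the given sites. Following rows away from the strip shows that they have at
least $i$ edges in total. By (\ref{fe}) this has probability at most
$(c\varepsilon)^i$, even given all inner and wall edges.

Call a wall edge \emph{dead} if it is closed or ends at a capped site. Each wall
site has two wall edges. Hence, given the inner edges,
\begin{equation}\label{dead}
\varphi'(\cK\text{ is capped and }l\text{ given wall edges are dead})
\leq(c\varepsilon^{1/4})^{l+|\cK|}\leq\delta^{l+|\cK|}.
\end{equation}

For a cluster $K$ of the inner edges, let $n_1(K)$ be the number of wall edges
from $K$ to $B\cup B'$, and let $n_2(K)$ be the number of its other wall edges. Put
$\mu=\sum_K\min(n_1,n_2)$. This is an increasing function of the inner edges. On
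$\cE$ each cluster lies inside or outside $U$. So all its wall edges of one of the
two kinds are dead, apart from at most $2j$ exceptions in total. Summing
(\ref{dead}) over the kinds and the exceptions gives
\[
\varphi'(\cE\mid\text{inner edges})\leq\delta^{|\cK|-2j}
\prod_{K:\,n_1n_2>0}\big((2\delta)^{n_1}+(2\delta)^{n_2}\big)\leq\delta^{|\cK|-2j}a^\mu .
\]
Under $\psi$ each wall edge is closed with conditional probability at least $a$.
Therefore $\psi(a^\mu)\leq Y_{R'-R}(B,B')$. (If $R'=R+1$, let $\mu$ count the edges
whose ends get different colors from $B,B'$. The same bounds hold, and we are
done.)

It remains to check that $\varphi'$ dominates $\psi$ on the inner edges. Fix all
inner edges but one, $e$. The probability that $e$ is closed is, for both measures,
the same increasing function of the probability that its ends are not connected off
$e$. If the ends lie in one inner cluster, the latter probability is 0 for both
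measures. Otherwise let $l$ be the smaller of the numbers of wall edges of the two
clusters. If $l=0$ it is 1 for both measures. If $l\geq1$ it is at most
$2\delta^l$ for $\varphi'$, by (\ref{dead}), and at least $a^l$ for $\psi$. Since
$\psi$ is monotone, Holley's criterion gives the domination.
\end{proof}

\section{Pinning of the hinge}\label{hinge}

Let $\PP$ and $\EE$ refer to the joint law of edges and spins in the two- or
three-color strip with $m=m_n(\lambda)$. In the three-color strip put
$\Delta=k+w$, computed for $\Gamma=M_0$, and let $Z_{\rm c}$ be $Z_F$ for the
corner case. In the two-color strip put $\Delta=w=0$ and $Z_{\rm c}=1$. The FKG
inequality and the comparison of boundary conditions give
\begin{equation}\label{low}
\varphi(D)\geq Z_{\rm c}\,Z_n(m_n)\geq Z_{\rm c}\exp\{Lf_n(\lambda)-\lambda m_nL-L\}.
\end{equation}
The next estimate says that the corner is disturbed by a bounded amount per unit
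length of the hinge, uniformly in $n$.

\begin{proposition}\label{pin}
$\PP(\Delta\geq j)\leq e^{CL-j}$.
\end{proposition}

\begin{proof}
Fix an admissible $M$. Let $K_i$ be the open cluster of the exterior of color $i$.
Let $D_i$ be the event that $K_i$ contains no exterior site of another color. We
first show that color 3 on $\Lambda_0$ is expensive:
\begin{equation}\label{three}
\varphi(D\mid M_0=M)\leq c^k(c\varepsilon^{1/2})^{w_3}\sum_{i=1,2}\varphi(D_i\mid M_0=M).
\end{equation}
On $D$, let $\hat K$ be $K_3$ with its finite holes filled, and let $\Pi$ be its edge
boundary. It is closed, it is connected by (G1), and it meets $M$ in the exterior.
By the maximality of $M$, each component of $\Pi\setminus M$ is attached to $M$
through a square that leaves $W_0$. By Lemma~\ref{dob}(b), there are at most
$c^{k+l}$ possible sets $\Pi\setminus M$ of size $l$.

We claim that $l\geq w_3$. Let $v\in\Lambda_0$ have $\chi_v=3$. If $v\in\hat K$,
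its row leaves $\hat K$ to the right of $v$, through an edge outside $W_0$. If
$v\notin\hat K$, follow the row to the left up to the first site of $\cN(M)$. That
site is in the rim of the component of $v$, hence in $K_3$, and no edge of $M$ has
been crossed. In both cases the row contains an edge of $\Pi\setminus M$.

Each edge of $\Pi$ has an end in $K_3$. So for $i=1$ or $i=2$, at least half of
the edges of $\Pi\setminus M$ do not touch $K_i$. The edges touching $K_i$
determine $D_i$. Given them, any prescribed set of at least $l/2$ other edges is
closed with probability at most $(q\varepsilon)^{l/2}$. Summing over
$\Pi\setminus M$ and over the half proves (\ref{three}).

Next apply Lemma~\ref{cut} to $[0,n]$, with $U=K_1$ on $D_1$ and with $U$ the
complement of $K_2$ on $D_2$. Here $B$ consists of the sites of $\Lambda_0$ whose
component has its rim in $U$. It differs from $A_0$ only among the $w$ sites where
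$\chi\neq\chi^0$. By Proposition~\ref{tilt},
\[
\varphi(D_i\mid M_0=M)\leq c^k(2e^{\lambda_0})^w\exp\{Lf_n(\lambda)-\lambda m_nL+CL\}.
\]
In the corner case $\operatorname{wt}(M)=\varepsilon^X$. Lemmas~\ref{lines}(i)
and~\ref{dob}(a) give $\Delta\leq c(X+w_3+L)$. Combining the last display with
(\ref{three}), (\ref{low}) and Lemma~\ref{dob}(c), we get
\[
\PP(X+w_3=l)\leq e^{CL}(c\varepsilon^{1/2})^l .
\]
Here $c$ does not depend on $\beta$, because $\lambda_0$ does not. The claim follows
for small $\varepsilon$.
\end{proof}

\section{The slope near the hinge}\label{slope}

For $1\leq R<n$ and a finite set $\Omega\subset\Lambda_R$, let $\err(\Omega)$ be
the number of $v\in\Omega$ with
$\mathbf 1\{\sigma_v=1\}\neq\mathbf 1\{v\in A_{m_R}\}$. For $s\geq1$ and
$V\geq3s$ put
\[
\cA_R=\{\Delta\leq sL,\ \per(M_R)\leq sL,\ |M_R\setminus M_0|\leq VL\}.
\]

\begin{proposition}\label{dev}
In both the two- and the three-color strip:

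(a) $\PP(\Delta\leq sL,\ |M_R\setminus M_0|\geq j)\leq e^{C(s+R)L-j}$.

(b) If $0\leq\eta\leq1$ and $|\lambda|+\eta\leq\lambda_0$, then
\[
\EE\Big[\mathbf 1_{\cA_R}\,e^{\eta(\err(\Omega)-2\delta|\Omega|)}\Big]
\leq\exp\big\{L\big(Q+Cs\sqrt{\log V}\,\big)\big\},
\]
where
$Q=f_R(\lambda+\eta)+f_R(\lambda-\eta)-f_R(\lambda)+f_{n-R}(\lambda)-f_n(\lambda)$.
\end{proposition}

\begin{proof}
Let $B_R$ be the set of sites of $\Lambda_R$ whose component in
$W_R\setminus M_R$ has a rim of color 1. Given $M_R=M$, it has at most
$c^{\per(M)}$ possible values. Apply Lemma~\ref{cut} to $[R,n]$ with
$U=\{\sigma=1\}$, and then use Proposition~\ref{tilt} and (\ref{low}). This gives
\begin{multline}\label{one}
\PP(M_R=M,\ B_R=B,\ \cK\text{ capped})\\
\leq\frac{\varphi(M_R=M)}{Z_{\rm c}}\,c^{\per(M)}\delta^{|\cK|}
e^{\lambda h(B)+L(f_{n-R}(\lambda)-f_n(\lambda)+C)}.
\end{multline}
Since $X\geq0$, Lemma~\ref{dob}(c) gives
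\begin{equation}\label{two}
\varphi(M_0\text{ is admissible and }\Delta\leq sL)\leq c^{sL}Z_{\rm c}.
\end{equation}

(a) Fix such an $M_0$. Each component of $M\setminus M_0$ is attached to $M_0$ near
$\Lambda_0$. So there are at most $c^{j+sL}$ sets $M$ with $|M\setminus M_0|=j$,
and each has conditional probability at most $(q\varepsilon)^j$. Suppose that the
row of $v\in\Lambda_R$ has no edge in $M\setminus M_0$ and meets $\Lambda_0$ at a
site with $\chi=\chi^0$. Then this row joins $v$, off $M$, to the rim for $M_0$ of
that color. Hence $|B\triangle A_0|\leq j+w$. Also $\per(M)\leq j$ and
$f_{n-R}-f_n\leq-f_R\leq CR$. Summing (\ref{one}) proves (a).

(b) \emph{Step 1: a small family of profiles.} Put $\ell=\sqrt{\log V}$, and let
$(M,B)$ occur on $\cA_R$. Regard $\Lambda_R$ as a square lattice in the coordinates
$(y,z)$. The boundary of $B$ has length at most $2sL$ and lies within distance 2 of
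$M\setminus M_0$. Erase its connected components of length at most $\ell$. This
gives a profile $B'$ with
\[
|B\triangle B'|\leq2s\ell L,
\]
whose boundary has at most $J=\lceil2sL/\ell\rceil$ components. Choose a root on
each of them.

By Lemma~\ref{dob}(b), the hinge and $M\setminus M_0$ lie in a connected set of at
most $cVL$ edges; in the two-color strip this is immediate. Walk around a spanning
tree of that set. This lists the roots so that the successive distances, starting
from the origin, sum to at most $cVL$. There are at most $(cVL/J)^{2J}$ such lists.
Given the roots, there are at most $c^{sL}$ boundaries. So $B'$ belongs to a fixed
family of at most $e^{cs\ell L}$ profiles.

\emph{Step 2: the strip $[0,R]$.} Fix $M_0$ and $B'$. Suppose that $M_R=M$, where
some pair $(M,B)$ as above leads to $B'$. Let $U$ be the union of the components of
$W_R\setminus M$ whose rims have color 1 in a configuration realizing this pair.
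Then the event $\cE$ of Lemma~\ref{cut} holds for $[0,R]$, with $j=2s\ell L$ and
with profiles $B_0,B'$. Here $B_0$ differs from $A_0$ only among $w\leq sL$
prescribed sites. Changing the color of one wall site changes $Y_R$ by a factor of
at most $a^{-2}$. So, given $M_0$, the total $\varphi$-probability of all such $M$
is at most
\[
e^{Cs\ell L}\,Y_R(A_0,B').
\]

\emph{Step 3: deviations.} By log-supermodularity,
\[
Y_R(A_0,B')\,Y_R(m_R)\leq Y_R(A_0,B'\cup A_{m_R})\,Y_R(A_0,B'\cap A_{m_R}).
\]
Bound the factors on the right by Proposition~\ref{tilt}, with the forces
$\lambda+\eta$ and $\lambda-\eta$ respectively. Since $Y_R(m_R)\geq Z_R(m_R)$, we
get
\[
Y_R(A_0,B')\,e^{\lambda h(B')+\eta|B'\triangle A_{m_R}|}
\leq e^{L(f_R(\lambda+\eta)+f_R(\lambda-\eta)-f_R(\lambda)+C)}.
\]
Replacing $B'$ by $B$ in the exponent on the left costs a factor $e^{cs\ell L}$.
Now sum (\ref{one}), using (\ref{two}) and Steps 1 and 2:
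\[
\EE\big[\mathbf 1_{\cA_R}\,e^{\eta|B_R\triangle A_{m_R}|}\,\mathbf 1\{\cK\text{ capped}\}\big]
\leq\delta^{|\cK|}e^{L(Q+Cs\ell)}.
\]
Multiply by $(e^\eta-1)^{|\cK|}$ and sum over $\cK\subset\Omega$. The claim follows,
because $e^\eta-1\leq2\eta$ and $\err(\Omega)$ is at most
$|B_R\triangle A_{m_R}|$ plus the number of capped sites in $\Omega$.
\end{proof}

Put $e_n(\lambda)=nf(\lambda)-f_n(\lambda)$. This sequence is nonnegative,
subadditive and $o(n)$. By superadditivity of $f_n$, and uniformly in $n$,
\begin{equation}\label{Q}
Q\leq R\big(f(\lambda+\eta)+f(\lambda-\eta)-2f(\lambda)\big)+2e_R(\lambda).
\end{equation}
Since $f_R(\lambda\pm\eta)\geq f_R(\lambda)\pm\eta m_R$, we also have
\begin{equation}\label{mR}
\pm\eta\,m_R\leq R\big(f(\lambda\pm\eta)-f(\lambda)\big)+e_R(\lambda).
\end{equation}

\section{A continuum of slopes}\label{many}

This section concerns the two-color strip. By Proposition~\ref{dev}(a),
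$\EE|M_{n-1}|\leq CnL$. So the numbers $s_R=1+1000\,\EE\per(M_R)/L$ satisfy
\begin{equation}\label{sR}
\sum_{R=1}^{n-1}s_R\leq Cn,\qquad\text{and}\qquad
\PP(\cA_R)\geq0.99\ \text{ for }s=s_R,\ V=Cn.
\end{equation}

\begin{lemma}\label{error}
$e_n(\lambda)\leq C\sqrt{\log n}$ for $n\geq2$.
\end{lemma}

\begin{proof}
Proposition~\ref{dev}(b) with $\eta=0$, together with (\ref{sR}), gives
$e_R+e_{n-R}\leq e_n+Cs_R\sqrt{\log n}$. Put $S_n=e_1+\dots+e_n$ and sum over $R$.
Then $2S_{n-1}\leq(n-1)e_n+Cn\sqrt{\log n}$, so
\[
\frac{S_{n-1}}{(n-1)n}\leq\frac{S_n}{n(n+1)}+\frac{C\sqrt{\log n}}{n^2}.
\]
Since $S_n=o(n^2)$, iteration gives $S_{n-1}\leq Cn\sqrt{\log n}$. By subadditivity,
$(n-1)e_n\leq2S_{n-1}$.
\end{proof}

What matters below is that this error is $o(\log n)$. In the language of crystal
shapes, the next statement says that two facets cannot meet along a sharp edge in
the range of directions considered.

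\begin{proposition}\label{edge}
There is no $\lambda_*\in(-\lambda_0,\lambda_0)$ such that $f$ is affine
immediately to the left and immediately to the right of $\lambda_*$, with different
slopes.
\end{proposition}

\begin{proof}
Suppose that $f$ has slope $\rho_1$ on $[\lambda_*-2\eta,\lambda_*]$ and slope
$\rho_2>\rho_1$ on $[\lambda_*,\lambda_*+2\eta]$, where $\eta>0$ is small. Put
$\lambda_1=\lambda_*-\eta$ and $\lambda_2=\lambda_*+\eta$. In this proof $n$ is
large, constants may depend on $\eta$ and $\rho_2-\rho_1$, and
$\xi=\mathbf 1\{\sigma=1\}$.

\emph{Step 1: the two interfaces are nearly straight.} For $\lambda=\lambda_i$, the
bounds (\ref{Q}), (\ref{mR}) and Lemma~\ref{error} show that $Q$ and
$|m_R-\rho_iR|$ are at most $C\sqrt{\log n}$. By (\ref{sR}), all but $n/20$ layers
have $s_R\leq C$ for both values of $i$. Call these layers \emph{regular}. On a
regular layer, Proposition~\ref{dev}(b) and (\ref{sR}) give
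\[
\EE\err(\Omega)\leq0.04|\Omega|+CL\sqrt{\log n}.
\]
So there is an integer $\ell$, with $2\leq\ell\leq C\sqrt{\log n}$, that has the
following property. Take a regular layer and $\ell$ consecutive heights $z$ with
$|z-\rho_iR|>\ell$. Then the average over these heights of
$\PP(\xi\neq\mathbf 1\{z\leq\rho_iR\})$ is at most $0.05$. This probability does
not depend on $y$.

\emph{Step 2: many copies that cross.} For $i=1,2$ and $|j|\leq3n$, take a copy of
the strip with boundary conditions $(A_j,A_{j+m_n(\lambda_i)})$. There are
$J\leq14n$ copies. Put
\[
l=\lceil10\ell/(\rho_2-\rho_1)\rceil,\qquad l'=\lfloor l(\rho_1+\rho_2)/2\rfloor .
\]
A \emph{test pair} consists of sites $u=(y,z)\in\Lambda_R$ and
$v=(y,z+l')\in\Lambda_{R+l}$, where $y$ is even, $1\leq z\leq n$,
$n/4\leq R\leq n/2$, and both layers are regular. There are at least $n^2L/16$ test
pairs.

Fix a test pair and consider the $\ell$ copies with $i=1$ and
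$z-j-\rho_1R\in[-3\ell,-2\ell)$. For them, $u$ is more than $\ell$ below the line
$j+\rho_1t$, and $v$ is more than $\ell$ above it. By Step 1, one of these copies
has $(\xi_u,\xi_v)=(1,0)$ with probability at least $0.9$. Assign this test to that
copy. In the same way, assign the test $(\xi_u,\xi_v)=(0,1)$ to a copy with $i=2$
that passes it with probability at least $0.9$.

Call a copy \emph{typical} if it fails at most a quarter of its tests. This has
probability at least $0.6$. If all copies are typical, then at least $n^2L/32$ test
pairs show $(1,0)$ in one copy and $(0,1)$ in another.

\emph{Step 3: a gain from each crossing.} Let $\zeta$ be a configuration of $\xi$ on
the sites of the test pairs. Let $g(\zeta,j,j')$ be $Z_n(A_j,A_{j'})$ times the
probability of $\zeta$ under these boundary conditions, for $|j|,|j'|\leq4n$. By
Lemma~\ref{fuzzy}, $g$ is log-supermodular. We claim that
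\begin{equation}\label{strict}
g(\zeta,j,j')\exp\Big\{-\gamma\sum_{\text{test pairs}}\zeta_u\zeta_v\Big\}
\quad\text{is log-supermodular, with }\gamma=e^{-Cl}.
\end{equation}
Fix a test pair and condition on all other test sites. Join $u$ to $v$ by a path of
length $l+2$ through a neighboring slice, which contains no test sites. All
one-site conditional probabilities of $\xi$ lie in $[e^{-C},1-e^{-C}]$. By
Lemma~\ref{fuzzy} they increase with the conditioning, and raising a neighbor from
0 to 1 multiplies the odds by at least $e^\beta$. Couple the laws given $\xi_u=0$
and $\xi_u=1$ monotonically, site by site along the path. The discrepancy is passed
on with probability at least $e^{-C}$ at each step. So the logarithm of the odds
ratio of $(\xi_u,\xi_v)$ is at least $e^{-Cl}$. This proves (\ref{strict}).

Suppose that $n_{10}$ copies show $(1,0)$ on a test pair and $n_{01}$ copies show
$(0,1)$. Sorting then increases the sum of $\zeta_u\zeta_v$ over the copies by
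$\min(n_{10},n_{01})$. By (\ref{strict}), sorting a family of typical copies
therefore multiplies the product of the values of $g$ by at least
$e^{\gamma n^2L/32}$.

\emph{Step 4: the contradiction.} Let $m^1,\dots,m^J$ be the height differences
between the two walls in the original copies. Let $\tilde m^1,\dots,\tilde m^J$ be
those of the sorted boundary conditions. They also lie in $[0,n]$, and they have
the same sum. Apply (\ref{rs}). On the left use $g$ restricted to the typical
configurations of each copy. On the right use $e^{-\gamma n^2L/(32J)}g$ restricted
to each sorted boundary condition. We obtain
\[
0.6^J\prod_\alpha Z_n(m^\alpha)\leq e^{-\gamma n^2L/32}\prod_\alpha Z_n(\tilde m^\alpha).
\]
Multiply by $\exp(\lambda_*L\sum m^\alpha)$ and let $L\to\infty$:
\[
\sum_\alpha\big(\lambda_*m^\alpha-d(n,m^\alpha)\big)\leq Jnf(\lambda_*)-\gamma n^2/32 .
\]
By (\ref{mR}), each term on the left is at least $nf(\lambda_*)-2e_n(\lambda_i)$,
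for its value of $i$. Hence $\gamma n\leq C\sqrt{\log n}$. Since
$\gamma\geq e^{-C\sqrt{\log n}}$, this is false for large $n$.
\end{proof}

Let $\Sigma$ be the set of points of $(-\lambda_0,\lambda_0)$ that have no
neighborhood on which $f$ is affine. It is relatively closed, and it is nonempty by
the choice of $\lambda_0$. By Proposition~\ref{edge} it has no isolated points. So
it has the cardinality of the continuum. The derivative $f'$ exists at all but
countably many points. It takes each value at most twice on $\Sigma$, because $f$
is affine between two points with equal derivatives. Therefore
\[
\Theta=\Big\{\arctan\frac{\rho}{1-\rho}:\ \rho=f'(\lambda)\in(0,1)
\text{ for some }|\lambda|<\lambda_0\Big\}
\]
has the cardinality of the continuum.

\section{Proof of the main theorems}\label{end}

Fix $\theta\in\Theta$, with the corresponding $\lambda$ and $\rho=f'(\lambda)$. The
ray of angle $\theta$ is $\{z=\rho t,\ t>0\}$. Take the three-color strip with
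$m=m_n(\lambda)$. Let $L\to\infty$ and then $n\to\infty$, along subsequences on
which the spin distributions converge. Both walls recede to infinity, so the limit
$\mu^\theta$ is a Gibbs state on $\Z^3$. We show that $\mu^\theta$-almost every
configuration has angle $\theta$.

Let $O$ be a closed disc in one of the two sectors. Call a site \emph{wrong} if
$\mathbf 1\{\sigma=1\}\neq\mathbf 1\{z\leq\rho t\}$ there. Let $E_y$ be the event
that more than a tenth of the sites of $NO$ in the slice $y$ are wrong. Constants
may now depend on $O$ and $\lambda$.

The transfer matrix $T$ from one slice to the next is positive semidefinite. For a
diagonal projection $P$, H\"older's inequality for traces gives
\[
\operatorname{Tr}(PT^L)\leq\big(\operatorname{Tr}(PT)^L\big)^{1/L}
\big(\operatorname{Tr}T^L\big)^{1-1/L}.
\]
This is the chessboard estimate \cite{FILS}
\begin{equation}\label{chess}
\PP(E_0)\leq\PP\Big(\bigcap_yE_y\Big)^{1/L}.
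\end{equation}

Let $N$ be large, let $R_1\leq CN$ be the last layer that meets $NO$, and let
$n>R_1$. Take $s=\sqrt N$ and $V=N^2$. By Propositions~\ref{pin} and~\ref{dev}(a),
outside an event of probability $2e^{(C-\sqrt N)L}$ we have
\[
\Delta\leq sL,\qquad|M_{R_1}\setminus M_0|\leq CNL .
\]
Then $\cA_R$ fails for at most $C\sqrt N$ layers $R\leq R_1$. These layers contain
only $O(N^{3/2})$ sites of $NO$ in each slice.

Let $\Omega_R$ be the set of sites of $\Lambda_R$ with $(x,z)\in NO$. By (\ref{mR})
and differentiability, $m_R/R\to\rho$. So for large $N$, the number of wrong sites
in $\Omega_R$ is $\err(\Omega_R)$. If all the events $E_y$ occur and the exceptional
event does not, then for some $R\leq R_1$ we have both $\cA_R$ and
\[
\err(\Omega_R)-2\delta|\Omega_R|\geq\alpha NL,
\]
where $\alpha>0$ depends only on $O$. By (\ref{Q}) and differentiability, we can fix
$\eta>0$ so small that $Q\leq\eta\alpha N/2$ for all large $N$. By
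Proposition~\ref{dev}(b), the probability that such an $R$ exists is at most
$CNe^{-\eta\alpha NL/3}$. With (\ref{chess}) this gives
\[
\PP(E_0)\leq e^{-\sqrt N/2}
\]
for all large $N$, uniformly in $n>R_1$, once $L$ is large.

The same bound holds for $\mu^\theta$, in every slice, and it is summable in $N$.
By the Borel--Cantelli lemma, the requirement on color 1 in the definition of the
angle holds almost surely, for all slices and rational discs at once. The symmetry
replaces $(\lambda,m_n,\rho)$ by $(-\lambda,n-m_n,1-\rho)$, so the same argument
gives the requirement on color 2.

Thus $\mu^\theta$ gives probability one to the configurations with angle $\theta$.
So does almost every pure state in its extremal decomposition \cite{Ge}. This proves
Theorem~\ref{t1}.

For Theorem~\ref{t2}, use the two-color strip instead. Its first wall stays at
$\Lambda_0$, so the limit is a Gibbs state of the halfspace. None of the estimates
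for this strip uses a third color.\ \rule{0.5em}{0.5em}

\end{document}
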